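\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\setenumerate{label=(\roman*)}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dvol}{dV}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}

\newcommand{\mC}{\mathcal{C}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

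\begin{document}

\title[Minimizers of the fourth order Willmore energy]{The Clifford and Veronese embeddings minimize the fourth order Willmore energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an explicit range of parameters, we bound the fourth order Willmore energy of a closed four-dimensional submanifold of $\bR^n$ sharply from below by its Euler characteristic and signature. Among orientable submanifolds, this identifies the minimizers of Euler characteristic four and three as the Clifford product $\bS^2\times\bS^2$ and, for $n\geq7$, the Veronese embedding of $\CP^2$. The same method proves the generalized Willmore conjecture for $\bS^2\times\bS^2$ in every codimension.
\end{abstract}
\maketitle

\section{Introduction}
Two problems have guided the study of the Willmore energy
\begin{equation*}
\mW(f)=\int_{\Sigma}|H|^2\dvol
\end{equation*}
of closed surfaces $f:\Sigma^2\to\bR^n$. The first asks whether the infimum in a given topological class is attained. For orientable surfaces it was solved by Simon \cite{Simon} and by Bauer and Kuwert \cite{BK}. The second asks what the minimizers are, and apart from round spheres few answers are known. Li and Yau \cite{LY} showed that the Veronese surface is the best projective plane. The case of tori is the Willmore conjecture, proved for $n=3$ by Marques and Neves \cite{MN} and for all $n$ in a recent preprint of Ni and Wang \cite{NW}:

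\begin{theorem}[Willmore conjecture]
Every immersed torus in $\bR^n$ satisfies $\mW\geq2\pi^2$, with equality exactly for the M\"obius images of the Clifford torus.
\end{theorem}

For an immersion $\Phi:\Sigma^4\to\bR^n$, let $H$ be the averaged mean curvature vector and $\mathring{L}$ the traceless second fundamental form. Guven \cite{Guven}, Graham--Reichert \cite{GR} and Zhang \cite{Zhang} found the M\"obius invariant energy
\begin{equation}\label{GR}
\mE_{GR}(\Phi)=\int_{\Sigma}\left(|\nabla^{\perp}H|^2-|\langle H,\mathring{L}\rangle|^2+3|H|^4\right)\dvol .
\end{equation}
It has no lower bound \cite{GR,Martino}, so one minimizes instead the fourth order Willmore energies
\begin{equation}\label{Emunu}
\mE^{(\mu,\nu)}(\Phi)=\mE_{GR}(\Phi)+\mu\int_{\Sigma}|\mathring{L}|^4\dvol+\nu\int_{\Sigma}|\mathring{L}^2|^2\dvol,
\end{equation}
where $\mathring{L}^2_{\alpha\beta}=\langle\mathring{L}_{\alpha\gamma},\mathring{L}_{\beta}{}^{\gamma}\rangle$. Throughout the paper $n\geq5$, immersions are smooth, and $\Sigma$ is closed and connected. We write $\chi$ for its Euler characteristic and, if it is oriented, $\tau$ for its signature.

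Wu and Yan \cite{WY} extended the connected sum inequality of Bauer and Kuwert to $\mE^{(\mu,\nu)}$. They then asked whether, for a suitable pair $(\mu,\nu)$, the infima
\begin{equation*}
\gamma^{(\mu,\nu)}_{k}=\inf\left\{\mE^{(\mu,\nu)}(\Phi)\;:\;\Phi:\Sigma^4\to\bR^n,\ \chi(\Sigma)=k\right\}
\end{equation*}
are attained. Since then a compactness theory \cite{MR} and a regularity theory \cite{BLMR,Lan} have been developed for energies of this type. To our knowledge, however, no minimizer other than the round sphere has been identified for any $(\mu,\nu)$.

In this paper we solve both the existence problem and the identification problem for $k=4$ and $k=3$. The minimizers are two minimal submanifolds of spheres, the Clifford product and the Veronese embedding of the complex projective plane:
\begin{equation*}
\mC=\bS^2\big(\tfrac{1}{\sqrt2}\big)\times\bS^2\big(\tfrac{1}{\sqrt2}\big)\subset\bS^5,\qquad \mV\cong\CP^2\subset\bS^7 .
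\end{equation*}
We say that $\Phi$ is \emph{M\"obius equivalent} to one of them if $\Phi$ is an embedding and some M\"obius transformation of $\bR^n\cup\{\infty\}=\bS^n$ carries its image to the model, placed in a great subsphere. We call $(\mu,\nu)$ \emph{admissible} if
\begin{equation}\label{admissible}
\kappa:=3+16\mu+4\nu\geq12\qquad\mbox{and}\qquad 4\mu+3\nu>0 .
\end{equation}
For example, every pair with $\mu\geq\frac{9}{16}$ and $\nu\geq0$ is admissible.

\begin{theorem}\label{Main 1}
Let $(\mu,\nu)$ be admissible, and let $\Phi:\Sigma^4\to\bR^n$ be an immersion of an orientable manifold which is not diffeomorphic to $\bS^4$. Then
\begin{equation}\label{main-inequality}
\mE^{(\mu,\nu)}(\Phi)\geq\frac{\kappa\pi^2}{2}\,\big(2\chi+3|\tau|\big).
\end{equation}
Equality holds if and only if $\Phi$ is M\"obius equivalent to $\mC$ or to $\mV$.
\end{theorem}

\begin{theorem}\label{Main 2}
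Let $(\mu,\nu)$ be admissible.
\begin{enumerate}
\item For every $n\geq5$ we have $\gamma^{(\mu,\nu)}_4=4\pi^2\kappa$. The minimizers are exactly the immersions M\"obius equivalent to $\mC$.
\item For every $n\geq7$, the least energy of an immersed orientable manifold with $\chi=3$ is $\frac92\pi^2\kappa$. The minimizers are exactly the immersions M\"obius equivalent to $\mV$. If $\mu\geq2$ and $\nu\geq0$, this remains true without orientability, so that $\gamma^{(\mu,\nu)}_3=\frac92\pi^2\kappa$.
\item Up to M\"obius equivalence, $\mC$ is the unique minimizer among all immersed simply connected four-manifolds other than homotopy spheres.
\end{enumerate}
\end{theorem}

The method also applies to the older conformal Willmore functional
\begin{equation*}
\mW_4(\Phi)=\int_{\Sigma}|\mathring{L}|^4\dvol .
\end{equation*}
The problem of minimizing it on $\bS^2\times\bS^2$ goes back to Kobayashi \cite{Kobayashi}. Guo, Li and Wang \cite{GLW} proved that $\mC$ is a stable critical point, and their generalized Willmore conjecture for products of two spheres predicts that it is the minimizer among hypersurfaces of this type. We prove this case of the conjecture, with no restriction on the codimension.

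\begin{theorem}\label{Main 3}
Let $\Phi:\Sigma^4\to\bR^n$ be an immersion of an orientable manifold which is not diffeomorphic to $\bS^4$. Then
\begin{equation}\label{W4-inequality}
\mW_4(\Phi)\geq8\pi^2\big(2\chi+3|\tau|\big),
\end{equation}
with equality if and only if $\Phi$ is M\"obius equivalent to $\mC$ or to $\mV$. In particular, every immersion of $\bS^2\times\bS^2$ satisfies $\mW_4\geq64\pi^2$, and equality characterizes $\mC$.
\end{theorem}

The proofs rest on a choice of conformal metric. We first rewrite $\mE_{GR}$ so that it can be evaluated in any metric conformal to the induced one. A linear eigenvalue problem then produces such a metric whose scalar curvature satisfies
\begin{equation*}
R=\lambda|\mathring{L}|^2
\end{equation*}
for a constant $\lambda$. This constant is bounded on both sides: the Gauss equation gives $\lambda>-1$, and the topology of $\Sigma$ gives $\lambda\leq2$. For $\lambda$ in this interval, the difference of the two sides of (\ref{main-inequality}) or (\ref{W4-inequality}) is a sum of nonnegative terms.

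Let us compare these results with earlier work. The closest in method is the theorem of Gursky \cite{Gursky} that $\int|W^+|^2\geq\frac{4\pi^2}{3}(2\chi+3\tau)$ when $b_2^+>0$ and the Yamabe constant is nonnegative. From that paper and from Gursky--LeBrun \cite{GL} we take the idea of choosing a conformal metric adapted to a Weitzenb\"ock formula and inserting it in the formula for $2\chi+3\tau$. Under Gursky's hypotheses, (\ref{W4-inequality}) follows from his theorem and Lemma \ref{algebra} below. Our choice of metric removes the hypothesis on the Yamabe constant, and it also controls the indefinite functional $\mE_{GR}$. The closest in statement is the work of Dameno and Tyrrell \cite{DT}, who obtained (\ref{W4-inequality}) for minimal hypersurfaces of $\bS^5$ with constant scalar curvature. The link between pointwise pinching of the second fundamental form and isotropic curvature is known, and $\mC$ and $\mV$ appear there as borderline cases; see Vlachos \cite{Vlachos} and the references therein.

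Some hypotheses are unavoidable. The round sphere has energy $8\pi^2<2\pi^2\kappa$, so $\bS^4$ must be excluded from Theorem \ref{Main 1}. Moreover, Theorem \ref{Main 2}(i) is false for $\kappa\leq4$ (Remark \ref{products}). We do not claim that (\ref{admissible}) is optimal, and the following remains open.

\begin{question}
Is $\mC$ the minimizer of $\mE^{(\mu,0)}$ in Euler characteristic four for $\frac1{16}<\mu<\frac9{16}$?
\end{question}

Section \ref{preliminary} collects the background material. The conformal form of the energy is derived in Section \ref{identity}, and Section \ref{weyl} expresses the self-dual Weyl tensor through $\mathring{L}$. We construct the conformal metric in Section \ref{metric}, prove the energy estimates in Section \ref{estimate}, and treat the case of equality in Section \ref{equality}. The main theorems are deduced in Section \ref{conclusion}.

\section{Preliminaries}\label{preliminary}
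\subsection{Submanifold geometry}
Let $g$ be the metric induced by $\Phi:\Sigma^4\to\bR^n$, with scalar curvature $R$ and traceless Ricci tensor $E$. Let $L$ be the second fundamental form and $H=\frac14\tr_gL$. Indices $\alpha,\beta,\gamma$ are tangential, $\alpha',\beta'$ are normal, and the squared norm of a tensor is the sum of the squares of its components in orthonormal frames. We abbreviate
\begin{equation}\label{ASBD}
A=\mathring{L},\qquad S=|A|^2,\qquad B=A^2-\frac S4\,g,\qquad D=\frac13\Div A .
\end{equation}
Thus $B$ is a traceless symmetric two-tensor and $D$ is a normal-valued one-form. The Gauss equation gives $\Ric=3|H|^2g+2\langle H,A\rangle-A^2$, and the Codazzi equation says that $\nabla L$ is totally symmetric. Hence
\begin{equation}\label{gauss-codazzi}
R+S=12|H|^2,\qquad E+B=2\langle H,A\rangle,\qquad D=\nabla^{\perp}H .
\end{equation}
Since $|A^2|^2=\frac14S^2+|B|^2$, we also have
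\begin{equation}\label{split}
\mE^{(\mu,\nu)}(\Phi)=\mE_{GR}(\Phi)+\int_{\Sigma}\left(\frac{\kappa-3}{16}S^2+\nu|B|^2\right)\dvol .
\end{equation}

For a conformal metric $\hat g=e^{2w}g$ on $\Sigma$ we set $\hat A=e^{w}A$, and we keep the metric and the connection of the normal bundle unchanged. We define $\hat S,\hat B,\hat D$ from $(\hat g,\hat A)$ by (\ref{ASBD}). With $Z=A(\nabla w,\cdot)$, the change of the Levi-Civita connection gives
\begin{equation}\label{nabla-A}
e^{-w}\hat\nabla_{\gamma}\hat A_{\alpha\beta}=\nabla_{\gamma}A_{\alpha\beta}-w_{\gamma}A_{\alpha\beta}-w_{\alpha}A_{\gamma\beta}-w_{\beta}A_{\alpha\gamma}+g_{\gamma\alpha}Z_{\beta}+g_{\gamma\beta}Z_{\alpha}.
\end{equation}
Taking a trace, and adding the usual laws for $R$ and $E$, we obtain
\begin{equation}\label{laws}
\begin{gathered}
\hat S=e^{-2w}S,\qquad \hat B=B,\qquad \hat D=e^{-w}(D+Z),\\
\hat R=e^{-2w}\left(R-6\Delta w-6|\nabla w|^2\right),\qquad \hat E=E-2\left(\nabla^2w-dw\otimes dw\right)_0,
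\end{gathered}
\end{equation}
where the subscript $0$ denotes the traceless part. These formulas hold between any two metrics of the conformal class. They show that $\int S^2\dvol$ and $\int|B|^2\dvol$ do not depend on the metric. They also show that
\begin{equation}\label{codazzi}
\hat C_{\gamma\alpha\beta}:=\hat\nabla_{\gamma}\hat A_{\alpha\beta}+\hat D_{\gamma}\hat g_{\alpha\beta}\quad\mbox{is totally symmetric}.
\end{equation}
Indeed, $C=\nabla L$ for the induced metric, and $e^{-w}\hat C-C$ is totally symmetric by (\ref{nabla-A}) and (\ref{laws}).

Suppose that $\hat g$ is induced by an ambient metric $e^{2\phi}|dx|^2$. Multiplication by $e^{-\phi}$ identifies the two normal bundles, together with their metrics and connections, and takes $\hat A$ to the new traceless second fundamental form. The new mean curvature vector is $e^{-2\phi}(H-(\nabla\phi)^{\perp})$.

\subsection{Curvature of four-manifolds}
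We refer to \cite{Besse} for the following facts. On an oriented Riemannian four-manifold, the Weyl tensor splits into traceless symmetric endomorphisms $W^{\pm}$ of the bundles $\Lambda^{\pm}$. We normalize the curvature operator of the unit sphere to be the identity, and write $|W^+|^2$ for the sum of the squares of the three eigenvalues of $W^+$. The Gauss--Bonnet--Chern and signature formulas combine to
\begin{equation}\label{GBC}
2\pi^2(2\chi+3\tau)=\int_{\Sigma}\left(|W^+|^2+\frac{R^2}{48}-\frac{|E|^2}{4}\right)\dvol .
\end{equation}
On $\Lambda^{\pm}$ the Hodge Laplacian equals $\nabla^*\nabla+\frac R3-2W^{\pm}$. The metric has \emph{positive isotropic curvature} if and only if both endomorphisms $\frac R3-2W^{\pm}$ are positive definite. In that case there are no nonzero harmonic two-forms, so $b_2=0$.

We need the next result only to cover rational homology spheres in Theorems \ref{Main 1} and \ref{Main 3}. It plays no role in Theorem \ref{Main 2}.

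\begin{theorem}[Chen--Tang--Zhu \cite{CTZ}]\label{PIC}
A closed four-manifold with positive isotropic curvature is diffeomorphic to $\bS^4$, $\mathbb{RP}^4$, a quotient $(\bS^3\times\bR)/\Gamma$, or a connected sum of these. Here $\Gamma$ is a discrete group of isometries acting freely and cocompactly.
\end{theorem}

\subsection{The two models}\label{models}
Identify $\bR^8$ with the traceless Hermitian $3\times3$ matrices, with $|X|^2=\tr X^2$. Then
\begin{equation*}
\mV=\left\{\sqrt{\tfrac32}\left(zz^*-\tfrac13\Id\right)\;:\;z\in\mathbb{C}^3,\ |z|=1\right\}\subset\bS^7
\end{equation*}
is isometric to $\CP^2$ with holomorphic sectional curvature $\frac43$. Both $\mC$ and $\mV$ are minimal in the sphere and are Einstein with $\Ric=2g$. Their volumes are $4\pi^2$ and $\frac92\pi^2$, and $(\chi,|\tau|)$ equals $(4,0)$ and $(3,1)$ respectively. In both cases, therefore,
\begin{equation}\label{volume}
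\Vol=\frac{\pi^2}{2}\big(2\chi+3|\tau|\big).
\end{equation}
On both, the solutions of $-\Delta f=4f$ are exactly the restrictions of linear functions on $\bR^6$, respectively $\bR^8$; see \cite{BGM}. This has the following well-known consequence.

\begin{lemma}\label{linear}
A minimal isometric immersion $\Psi$ of $\mC$ or $\mV$ into $\bS^n$ is the restriction of a linear isometry into $\bR^{n+1}$.
\end{lemma}
\begin{proof}
Since $-\Delta\Psi=4\Psi$, the map $\Psi$ is the restriction of a linear map $T$. The quadratic form $q(v)=|Tv|^2-|v|^2$ vanishes on all tangent vectors of the model. Every vector of $\bR^3\times\bR^3$ is tangent to $\mC$ somewhere, so $q=0$ in that case. The tangent vectors of $\mV$ are the matrices with spectrum $\{t,0,-t\}$. The traceless Hermitian matrices which are diagonal in a given unitary basis form a plane, and $q$ vanishes on three distinct lines of this plane. Hence $q$ vanishes on each such plane, and these planes cover $\bR^8$.
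\end{proof}

\section{Energy identity under conformal change}\label{identity}
The identity below is an integrated form of the transformation law of the extrinsic $Q$-curvature of Case, Graham and Kuo \cite{CGK}. We give a direct proof.

\begin{lemma}\label{conformal-form}
For every metric $\hat g$ conformal to $g$,
\begin{equation}\label{GR-conformal}
\mE_{GR}(\Phi)=\int_{\Sigma}\left(|\hat D|^2+\frac{(\hat R+\hat S)^2}{48}-\frac{|\hat E+\hat B|^2}{4}\right)\dvol_{\hat g},
\end{equation}
where the norms are taken with respect to $\hat g$.
\end{lemma}
\begin{proof}
Denote the right-hand side by $\mF(\hat g)$. By (\ref{GR}) and (\ref{gauss-codazzi}) we have $\mF(g)=\mE_{GR}(\Phi)$. It suffices to show that the conformal variation of $\mF$ vanishes at every metric of the class. Fix such a metric and omit the hats.

Put $\xi_{\beta}=\langle A_{\alpha\beta},D^{\alpha}\rangle$. By (\ref{codazzi}) and $\tr A=0$,
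\begin{align*}
\nabla^{\alpha}A^2_{\alpha\beta}&=3\xi_{\beta}+\langle A^{\alpha\gamma},\nabla_{\alpha}A_{\gamma\beta}\rangle\\
&=3\xi_{\beta}+\langle A^{\alpha\gamma},\nabla_{\beta}A_{\alpha\gamma}+D_{\beta}g_{\alpha\gamma}-D_{\alpha}g_{\gamma\beta}\rangle=2\xi_{\beta}+\tfrac12\nabla_{\beta}S .
\end{align*}
Hence $\Div B=2\xi+\frac14dS$. The Bianchi identity gives $\Div E=\frac14dR$. Using (\ref{laws}) and integrating by parts, we find
\begin{align*}
\frac{d}{dt}\Big|_{t=0}\mF(e^{2tw}g)&=\int_{\Sigma}\left(2\langle\xi,dw\rangle-\tfrac14(R+S)\Delta w+\langle E+B,\nabla^2w\rangle\right)\dvol\\
&=\int_{\Sigma}\left\langle2\xi+\tfrac14d(R+S)-\Div(E+B),dw\right\rangle\dvol=0.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{model-energy}
If $\Phi$ is M\"obius equivalent to $\mC$ or $\mV$, then equality holds in (\ref{main-inequality}) and (\ref{W4-inequality}).
\end{lemma}
\begin{proof}
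Let $\hat g$ be the metric of the model. Then $\hat A$ is the second fundamental form of a minimal submanifold of the sphere, so $\hat D=0$ and $\hat A^2=3\hat g-\Ric_{\hat g}=\hat g$. Thus $\hat S=4$, $\hat R=8$ and $\hat E=\hat B=0$. By (\ref{split}) and (\ref{GR-conformal}), $\mE^{(\mu,\nu)}=\kappa\Vol(\hat g)$ and $\mW_4=16\Vol(\hat g)$. Now use (\ref{volume}).
\end{proof}

\begin{remark}\label{products}
The products $\bS^2(r)\times\bS^2(\sqrt{1-r^2})\subset\bS^5$ have principal curvatures $h\pm t$, where $t^2=1+h^2$ and $h$ takes every real value. Their volume is $4\pi^2/t^2$, and $\hat S=4t^2$, $\hat R=8t^2$, $|\hat E|^2=16h^2t^2$, $\hat B=0$, $\hat D=0$. Therefore
\begin{equation*}
\mE^{(\mu,\nu)}=4\pi^2\left(\kappa+(\kappa-4)h^2\right).
\end{equation*}
So $\gamma^{(\mu,\nu)}_4=-\infty$ if $\kappa<4$, and for $\kappa=4$ all these products have the energy of $\mC$. For $\mu=\nu=0$ this family was considered in \cite{GR}.
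\end{remark}

\section{The self-dual Weyl tensor}\label{weyl}
In this section $\Sigma$ is oriented. We work at one point with an arbitrary metric of the conformal class, and omit the hats.

A unit element $\omega\in\Lambda^{\pm}$ determines an orthogonal complex structure, whose K\"ahler form is $\sqrt2\,\omega$. Suitably oriented orthonormal bases of $\Lambda^+$ and $\Lambda^-$ give in this way two quaternionic triples $I_1,I_2,I_3$ and $K_1,K_2,K_3$, with $I_1I_2=I_3$ and $K_1K_2=K_3$. Each $I_p$ commutes with each $K_q$, and the nine endomorphisms $\frac12I_pK_q$ form an orthonormal basis of the traceless symmetric endomorphisms. We write
\begin{equation*}
A^{\alpha'}=\frac12\sum_{p,q}a^{\alpha'}_{pq}I_pK_q,\qquad a^{\alpha'}_p=\big(a^{\alpha'}_{p1},a^{\alpha'}_{p2},a^{\alpha'}_{p3}\big)\in\bR^3,\qquad G_{pr}=\sum_{\alpha'}a^{\alpha'}_p\cdot a^{\alpha'}_r .
\end{equation*}
The matrix $(G_{pr})$ defines a nonnegative symmetric endomorphism $G$ of $\Lambda^+$ which does not depend on the bases, and $\tr G=S$. Let $\sigma$ be the second elementary symmetric function of its eigenvalues.

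\begin{lemma}\label{algebra}
The following hold in every codimension.
\begin{enumerate}
\item Let $\omega\in\Lambda^+$ be a unit element with complex structure $I$. Then $\langle G\omega,\omega\rangle\leq S$, with equality if and only if $A(I\cdot,I\cdot)=A$.
\item $W^+=\frac12\left(G-\frac S3\Id\right)$. Consequently,
\begin{equation*}
|W^+|^2=\frac{S^2}{6}-\frac{\sigma}{2}\qquad\mbox{and}\qquad\frac R3-2W^{\pm}\geq\frac{R-2S}{3}.
\end{equation*}
\item $|B|^2\leq\sigma\leq\frac13S^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the basis with $I_1=I$. Write $A=A'+A''$, where $A'$ collects the terms with $p=1$. Then $A'$ commutes with $I$, $A''$ anticommutes with $I$, and $|A'|^2=\langle G\omega,\omega\rangle$. This proves (i).

Both sides of the first formula in (ii) are multiplied by $e^{-2w}$ under a conformal change, so we may use the induced metric. By the Gauss equation its curvature operator is $\sum_{\alpha'}\Lambda^2L^{\alpha'}$. The terms containing $H$ are Kulkarni--Nomizu products with $g$ and do not contribute to the Weyl tensor. Hence $W^+$ is the traceless part of the $\Lambda^+$ block of $\sum_{\alpha'}\Lambda^2A^{\alpha'}$. Since $-IAI=A'-A''$,
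\begin{align*}
\sum_{\alpha'}\langle(\Lambda^2A^{\alpha'})\omega,\omega\rangle&=-\frac14\sum_{\alpha'}\tr\big(A^{\alpha'}IA^{\alpha'}I\big)\\
&=\frac14\left(|A'|^2-|A''|^2\right)=\frac12\langle G\omega,\omega\rangle-\frac S4 .
\end{align*}
This gives the formula for $W^+$. Its norm follows from $|G|^2=S^2-2\sigma$. The inequality for $W^+$ follows from $G\leq S\Id$, and the one for $W^-$ by reversing the orientation.

For (iii), choose the basis so that $G$ is diagonal. Expanding $A^2$ with the quaternion relations, we find $B=\frac12\sum_{p,q}b_{pq}I_pK_q$, where the rows of $(b_{pq})$ are
\begin{equation*}
\sum_{\alpha'}a^{\alpha'}_2\times a^{\alpha'}_3,\qquad\sum_{\alpha'}a^{\alpha'}_3\times a^{\alpha'}_1,\qquad\sum_{\alpha'}a^{\alpha'}_1\times a^{\alpha'}_2 .
\end{equation*}
By the Cauchy--Schwarz inequality,
\begin{equation*}
|B|^2\leq G_{22}G_{33}+G_{33}G_{11}+G_{11}G_{22}=\sigma\leq\tfrac13(\tr G)^2.\qedhere
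\end{equation*}
\end{proof}

\section{Construction of the conformal metric}\label{metric}
We return to the convention that quantities without a hat refer to the induced metric.

\begin{lemma}\label{gauge}
Let $\Sigma$ be oriented and not diffeomorphic to $\bS^4$. There are a smooth metric $\hat g$ conformal to $g$ and a constant $\lambda>-1$ such that
\begin{equation}\label{gauge-equation}
\hat R=\lambda\hat S .
\end{equation}
If $2\chi+3|\tau|>0$, then $\lambda\leq2$.
\end{lemma}
\begin{proof}
Let $\mL=-6\Delta+12|H|^2$. By (\ref{gauss-codazzi}) and (\ref{laws}), a metric $\hat g=u^2g$ satisfies
\begin{equation}\label{L}
\hat R+\hat S=u^{-3}\mL u,\qquad\hat S=u^{-2}S .
\end{equation}
A closed submanifold of $\bR^n$ is not minimal, so $\int u\mL u$ is equivalent to the square of the $W^{1,2}$ norm. Moreover $S\not\equiv0$, because a closed totally umbilic submanifold is a round sphere. By Rellich's theorem,
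\begin{equation*}
\Lambda=\inf\left\{\int_{\Sigma}\left(6|\nabla u|^2+12|H|^2u^2\right)\dvol\;:\;\int_{\Sigma}Su^2\dvol=1\right\}
\end{equation*}
is positive and is attained by some $u\geq0$. This function solves the linear equation $\mL u=\Lambda Su$. It is therefore smooth, and it is positive by the strong maximum principle. By (\ref{L}), the metric $u^2g$ satisfies (\ref{gauge-equation}) with $\lambda=\Lambda-1>-1$. Umbilic points cause no difficulty here.

Suppose now that $2\chi+3|\tau|>0$ and $\lambda>2$. Then $\Lambda>3$, so the operator $\mL-3S\geq(1-3/\Lambda)\mL$ is positive definite. Let $v>0$ be its first eigenfunction. By (\ref{L}), the metric $\tilde g=v^2g$ satisfies
\begin{equation*}
\tilde R-2\tilde S=v^{-3}(\mL-3S)v>0 .
\end{equation*}
By Lemma \ref{algebra}(ii) it has positive isotropic curvature. Hence $b_2=0$ and $\tau=0$, and $0<\chi=2-2b_1$ forces $\chi=2$. We apply Theorem \ref{PIC}. There is no summand $\mathbb{RP}^4$, since $\Sigma$ is orientable. Each quotient of $\bS^3\times\bR$ has Euler characteristic zero, so a connected sum with $j$ such summands has $\chi=2-2j$. Thus $j=0$ and $\Sigma$ is diffeomorphic to $\bS^4$, a contradiction.
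\end{proof}

\section{Energy estimate}\label{estimate}
\subsection{The orientable case}
\begin{lemma}\label{deficit}
Let $\Sigma$ be oriented, and suppose that a metric of the conformal class satisfies (\ref{gauge-equation}). With all quantities computed in this metric and the hats omitted,
\begin{equation}\label{deficit-W}
\mW_4(\Phi)-8\pi^2(2\chi+3\tau)=\int_{\Sigma}\left(\frac{4-\lambda^2}{12}S^2+2\sigma+|E|^2\right)\dvol
\end{equation}
and
\begin{equation}\label{deficit-E}
\begin{split}
\mE^{(\mu,\nu)}&(\Phi)-\frac{\kappa\pi^2}{2}(2\chi+3\tau)\\
={}&\frac{2-\lambda}{192}\Big((\kappa-4)(1+\lambda)+\kappa-12\Big)\mW_4(\Phi)\\
&+\int_{\Sigma}\left(|D|^2+\frac{\kappa-12}{16}|E|^2+\frac18|2E-B|^2\right)\dvol\\
&+\int_{\Sigma}\left(\frac{\kappa}{8}\left(\sigma-|B|^2\right)+\frac{4\mu+3\nu}{2}|B|^2\right)\dvol .
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
Inserting Lemma \ref{algebra}(ii) and $R=\lambda S$ in (\ref{GBC}), we get
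\begin{equation*}
8\pi^2(2\chi+3\tau)=\int_{\Sigma}\left(\frac{8+\lambda^2}{12}S^2-2\sigma-|E|^2\right)\dvol,
\end{equation*}
which is (\ref{deficit-W}). Next, (\ref{split}) and Lemma \ref{conformal-form} give
\begin{equation*}
\mE^{(\mu,\nu)}(\Phi)-\frac{\kappa}{16}\mW_4(\Phi)=\int_{\Sigma}\left(|D|^2+\frac{(1+\lambda)^2-9}{48}S^2+\nu|B|^2-\frac{|E+B|^2}{4}\right)\dvol .
\end{equation*}
We add $\frac{\kappa}{16}$ times (\ref{deficit-W}). The coefficient of $S^2$ becomes
\begin{equation*}
\frac{(\lambda-2)(\lambda+4)}{48}+\frac{\kappa(4-\lambda^2)}{192}=\frac{2-\lambda}{192}\Big((\kappa-4)(1+\lambda)+\kappa-12\Big).
\end{equation*}
The remaining terms are brought to the form (\ref{deficit-E}) by the identities
\begin{equation*}
|E+B|^2=3|E|^2+\frac32|B|^2-\frac12|2E-B|^2,\qquad\frac{\kappa-3}{8}+\nu=\frac{4\mu+3\nu}{2}.\qedhere
\end{equation*}
\end{proof}

\subsection{A bound without orientability}
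The following rougher estimate is used only for the last assertion of Theorem \ref{Main 2}(ii). It follows the method of Chern and Lashof \cite{CL}, which Shiohama and Xu \cite{SX} applied to the traceless second fundamental form.

\begin{lemma}\label{morse}
Let $\mu\geq2$, $\nu\geq0$ and $a=\mu+\frac{\nu}{4}$. Let $\beta_j$ be the Betti numbers of $\Sigma$ with $\bZ_2$ coefficients. Then
\begin{equation*}
\mE^{(\mu,\nu)}(\Phi)\geq8\pi^2+\frac{64\pi^2}{9}\left(a-\frac1{12}\right)(2\beta_1+3\beta_2).
\end{equation*}
\end{lemma}
\begin{proof}
Write a real symmetric $4\times4$ matrix as $X=h\Id+Y$ with $Y$ traceless, and set
\begin{equation*}
F(X)=3h^4-h^2|Y|^2+a|Y|^4\geq\left(a-\tfrac1{12}\right)|Y|^4 .
\end{equation*}
We claim that $F(X)\geq c_j|\det X|$ whenever $X$ is invertible of index $j$, where
\begin{equation*}
c_0=c_4=3,\qquad c_1=c_3=\tfrac{16}{3}\left(a-\tfrac1{12}\right),\qquad c_2=16\left(a-\tfrac1{12}\right).
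\end{equation*}
For $j=0,4$ we expand the determinant and use $|\tr Y^3|\leq|Y|^3$ and $|\det Y|\leq\frac1{16}|Y|^4$:
\begin{equation*}
F(X)-3\det X=\tfrac12h^2|Y|^2-h\tr Y^3-3\det Y+a|Y|^4\geq\left(a-\tfrac{11}{16}\right)|Y|^4\geq0 .
\end{equation*}
For $j=1,2,3$, let $-p$ and $q$ be the means of the negative and of the positive eigenvalues. Then $|\det X|\leq p^jq^{4-j}$ and $|Y|^2\geq\frac{j(4-j)}{4}(p+q)^2$. Since $p^2q^2\leq\frac1{16}(p+q)^4$ and $\max(pq^3,p^3q)\leq\frac{27}{256}(p+q)^4$, the claim follows.

Let $v$ be a standard Gaussian vector in $\bR^n$. Almost surely $\langle v,\Phi\rangle$ is a Morse function, and its number $m_j(v)$ of critical points of index $j$ is at least $\beta_j$. Let $\zeta$ be a standard Gaussian vector in the normal space at a point, and put $L_{\zeta}=\langle L,\zeta\rangle$. The map $(x,\zeta)\mapsto\zeta$ from the normal bundle to $\bR^n$ has Jacobian $|\det L_{\zeta}|$. The area formula and the claim therefore give
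\begin{equation*}
4\pi^2\sum_jc_j\beta_j\leq4\pi^2\sum_jc_j\,\bE\,m_j(v)\leq\int_{\Sigma}\bE\,F(L_{\zeta})\dvol .
\end{equation*}
Computing the fourth moments and using the Cauchy--Schwarz inequality,
\begin{align*}
\bE\,F(L_{\zeta})&=9|H|^4-|H|^2S-2|\langle H,A\rangle|^2+a\Big(S^2+2\sum_{\alpha',\beta'}\langle A^{\alpha'},A^{\beta'}\rangle^2\Big)\\
&\leq3\left(3|H|^4-|\langle H,A\rangle|^2+aS^2\right).
\end{align*}
By (\ref{GR}) and (\ref{split}), the integral of the last expression is at most $3\mE^{(\mu,\nu)}(\Phi)$. The lemma follows, because $\beta_0=\beta_4=1$ and $\beta_3=\beta_1$.
\end{proof}

\section{The equality case}\label{equality}
\begin{lemma}\label{rigidity}
Let $\Sigma$ be oriented and $S\not\equiv0$. Suppose that a metric $\hat g$ conformal to $g$ satisfies
\begin{equation*}
\hat R=2\hat S,\qquad\hat E=0,\qquad\hat\sigma=0 .
\end{equation*}
Then $\Phi$ is M\"obius equivalent to $\mC$ or to $\mV$.
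\end{lemma}
\begin{proof}
The metric $\hat g$ is Einstein, so $\hat R=2\hat S$ is a positive constant. After scaling, $\hat R=8$ and $\hat S=4$. By Myers' theorem the universal cover $\widetilde\Sigma$ is compact. Lemma \ref{algebra}(iii) gives $\hat B=0$.

\emph{Step 1: $\hat A$ is parallel.} In this step we work on $(\widetilde\Sigma,\hat g)$ and omit the hats. Since $\sigma=0$, the eigenvalues of $G$ are $4,0,0$. Its image is a line bundle over a simply connected manifold, so it has a smooth unit section $\omega$. Let $I$ be the corresponding almost complex structure.

By Lemma \ref{algebra}(ii), $W^+=2\,\omega\otimes\omega-\frac23\Id_{\Lambda^+}$. On an Einstein four-manifold $W^+$ is divergence free. Hence
\begin{equation*}
(\nabla^{\alpha}\omega_{\alpha\beta})\,\omega+\omega_{\alpha\beta}\nabla^{\alpha}\omega=0 .
\end{equation*}
The two terms are orthogonal because $|\omega|$ is constant, so the second one vanishes. As $\omega$ is nondegenerate, $\nabla\omega=0$, and the metric is K\"ahler. (This is a special case of a theorem of Derdzi\'nski \cite{Derdzinski}.)

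By Lemma \ref{algebra}(i), $A(I\cdot,I\cdot)=A$. Since $I$ is parallel, the tensor $C$ of (\ref{codazzi}) satisfies $C(X,IY,IZ)=C(X,Y,Z)$. As $C$ is totally symmetric, moving $I$ from one argument to any other changes the sign. Thus
\begin{equation*}
C(IX,Y,Z)=-C(X,IY,Z)=C(X,Y,IZ)=-C(IX,Y,Z),
\end{equation*}
and $C=0$. The trace over the last two arguments gives $D=0$, and then $\nabla A=0$.

The Weyl tensor is a quadratic expression in $A$, so the whole curvature tensor is parallel. Therefore $\widetilde\Sigma$ is a compact simply connected Hermitian symmetric space of complex dimension two with $\Ric=2\hat g$. It is isometric to $\mC$ or to $\mV$.

\emph{Step 2: a M\"obius image of $\Phi$ is minimal in $\bS^n$.} Write $\hat g=\rho^{-2}g$. From now on, quantities without a hat refer to the induced metric $g$. By (\ref{gauss-codazzi}) and (\ref{laws}) with $w=-\ln\rho$, the equations $\hat E+\hat B=0$ and $\hat D=0$ read
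\begin{equation*}
\nabla^2\rho+\rho\langle H,L\rangle=fg,\qquad\rho\nabla^{\perp}H=A(\nabla\rho,\cdot),
\end{equation*}
where $f=\frac14\Delta\rho+\rho|H|^2$. These are the tangential and normal parts of the single equation
\begin{equation*}
dV=f\,d\Phi,\qquad V:=d\Phi(\nabla\rho)-\rho H .
\end{equation*}
Differentiating gives $df\wedge d\Phi=0$. Hence $f$ is constant and $V=f\Phi+b$ for some $b\in\bR^n$. Using (\ref{gauss-codazzi}) and (\ref{laws}) once more,
\begin{equation*}
12=\hat R+\hat S=12\rho^2|H|^2+6\rho\Delta\rho-12|\nabla\rho|^2=24\rho f-12|V|^2 .
\end{equation*}
So $2\rho f=1+|V|^2$. In particular $f>0$, and $V$ is the image of $\Phi$ under a similarity.

Give $\bR^n$ the round metric $e^{2\phi}|dx|^2$ with $e^{\phi}=2/(1+|x|^2)$. The metric induced by $V$ is then $4f^2(1+|V|^2)^{-2}g=\hat g$. The Euclidean mean curvature vector of $V$ is $H/f$, and along $V$
\begin{equation*}
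(\nabla\phi)^{\perp}=-\frac{2V^{\perp}}{1+|V|^2}=\frac{2\rho H}{2\rho f}=\frac Hf .
\end{equation*}
Therefore $V$ is a minimal isometric immersion of $(\Sigma,\hat g)$ into $\bS^n$.

By Step 1 and Lemma \ref{linear}, the lift of $V$ to $\widetilde\Sigma$ is congruent to the standard embedding of $\mC$ or $\mV$. This lift is injective, so $\widetilde\Sigma=\Sigma$, and the lemma is proved.
\end{proof}

\section{Proof of Main Results}\label{conclusion}
\begin{proof}[Proof of Theorems \ref{Main 1} and \ref{Main 3}]
We orient $\Sigma$ so that $\tau\geq0$. Since $\Sigma$ is not diffeomorphic to $\bS^4$, the immersion is not totally umbilic, and $\mW_4(\Phi)>0$.

The energy $\mE^{(\mu,\nu)}(\Phi)$ is positive as well. Indeed, with $a=\frac{\kappa-3}{16}$, admissibility means $a\geq\frac9{16}$ and $\nu>-2a$. Lemma \ref{algebra}(iii) then gives $aS^2+\nu|B|^2\geq\frac a3S^2\geq\frac3{16}S^2$, while the integrand of (\ref{GR}) is at least $3|H|^4-|H|^2S\geq-\frac1{12}S^2$. So both inequalities hold strictly if $2\chi+3\tau\leq0$.

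Assume that $2\chi+3\tau>0$. Lemma \ref{gauge} provides a conformal metric with $\hat R=\lambda\hat S$ and $-1<\lambda\leq2$. By (\ref{admissible}) and Lemma \ref{algebra}(iii), every term on the right-hand sides of (\ref{deficit-W}) and (\ref{deficit-E}) is nonnegative. This proves (\ref{W4-inequality}) and (\ref{main-inequality}).

If equality holds in (\ref{W4-inequality}), then (\ref{deficit-W}) gives $\lambda=2$, $\hat\sigma=0$ and $\hat E=0$. Suppose that equality holds in (\ref{main-inequality}). Since $(\kappa-4)(1+\lambda)+\kappa-12>0$, the identity (\ref{deficit-E}) gives $\lambda=2$, $\hat B=0$, $2\hat E=\hat B$ and $\hat\sigma=|\hat B|^2$, so again $\hat\sigma=0$ and $\hat E=0$. In both cases Lemma \ref{rigidity} shows that $\Phi$ is M\"obius equivalent to $\mC$ or $\mV$. The converse is Lemma \ref{model-energy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main 2}]
By Lemma \ref{model-energy}, $\mC$ and $\mV$ have energies $4\pi^2\kappa$ and $\frac92\pi^2\kappa$. They can be placed in $\bR^n$ for $n\geq5$ and $n\geq7$ respectively.

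(i) For orientable $\Sigma$ with $\chi=4$, the claim follows from Theorem \ref{Main 1}. If $\Sigma$ is not orientable, its orientation cover is immersed with twice the energy and has Euler characteristic $8$. Theorem \ref{Main 1} holds strictly for this cover, so $\mE^{(\mu,\nu)}(\Phi)>4\pi^2\kappa$.

(ii) On an oriented four-manifold, $\tau\equiv b_2\equiv\chi \pmod 2$. Hence $\chi=3$ implies $2\chi+3|\tau|\geq9$, and Theorem \ref{Main 1} applies. Now let $\Sigma$ be nonorientable with $\chi=3$, and let $\mu\geq2$, $\nu\geq0$. Then $\beta_1\geq1$ and $\beta_2=1+2\beta_1\geq3$. With $a=\mu+\frac{\nu}{4}\geq2$, Lemma \ref{morse} gives
\begin{align*}
\mE^{(\mu,\nu)}(\Phi)-\frac92\pi^2\kappa&\geq\pi^2\left(8+\frac{704}{9}\Big(a-\frac1{12}\Big)-\frac{27}{2}-72a\right)\\
&=\frac{336a-649}{54}\,\pi^2>0 .
\end{align*}

(iii) A simply connected four-manifold which is not a homotopy sphere has $b_2\geq1$ and $\chi=2+b_2$. If $b_2=1$, then $2\chi+3|\tau|=9$. If $b_2\geq2$, then $2\chi+3|\tau|\geq8$. By Theorem \ref{Main 1} the energy is at least $4\pi^2\kappa$, with equality only for $\mC$.
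\end{proof}

\end{document}
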